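# Sharp persistence asymptotics for integrated random walks, random polynomials and Gaussian processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the α-fold integral of any centred random walk or Lévy process with finite variance stays below a fixed positive level up to time $T$ with probability $(C+o(1))T^{-\theta(\alpha)}$. This holds for every $\alpha>0$, and the exponent is that of Brownian motion. By the same method, a polynomial of even degree $n$ with i.i.d. centred coefficients of finite variance has no real zero with probability $(C+o(1))n^{-3/4}$. Both results rest on a general theorem giving pure exponential asymptotics for the persistence of stationary Gaussian processes.

## 1. Results

Let $S$ be a Lévy process or a random walk started at $0$. For a random walk put $S_t=S_{\lfloor t\rfloor}$. Fix $\alpha>0$ and a locally integrable $\kappa\ge0$ such that, for some $a,\delta>0$,
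$$\int_0^t|\kappa(s)-as^{\alpha-1}|\,ds=O(t^{\alpha-\delta})\qquad(t\to\infty).\tag{1.1}$$
Put
$$A_t=\int_0^t\kappa(t-s)S_s\,ds .$$
Fractional integration is the case $\kappa(s)=s^{\alpha-1}/\Gamma(\alpha)$. The iterated sums $S^{(0)}=S$, $S^{(m)}_n=\sum_{i\le n}S^{(m-1)}_i$ of a random walk are also covered: $S_n^{(m)}=A_{n+1}$ for $\kappa(s)=\binom{\lceil s\rceil+m-2}{m-1}$ and $\alpha=m$.

Let $\theta(\alpha)$ be the persistence exponent of α-fold integrated Brownian motion. By [AD] it exists and lies in $(0,1/2]$. It is classical that $\theta(1)=1/4$.

**Theorem 1.** Suppose $ES_1=0$ and $0<ES_1^2<\infty$. Let $J=[0,\infty)$ or $J=\mathbb N_0$. Let $x>0$, or $x\ge0$ if $S$ is a random walk. Then there is $C\in(0,\infty)$ such that
$$P\big(A_t\le x\text{ for all }t\in J\cap[0,T]\big)\sim C\,T^{-\theta(\alpha)} .$$
For a random walk and $m\ge1$, also $P(S^{(m)}_1>0,\dots,S^{(m)}_n>0)\sim C'n^{-\theta(m)}$ with $C'\in(0,\infty)$.

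**Theorem 2.** Let $\xi_0,\xi_1,\dots$ be i.i.d. with $E\xi_0=0$ and $0<E\xi_0^2<\infty$. Then there is $C\in(0,\infty)$ such that, as $n\to\infty$ through even integers,
$$P\Big(\sum_{i=0}^n\xi_it^i\text{ has no real zero}\Big)\sim C\,n^{-3/4}.$$

**Theorem 3.** Let $Y$ be a continuous centred stationary Gaussian process whose covariance $r$ satisfies $r\ge0$, $r(0)>0$ and $\sum_{k\ge1}k\max_{[k,k+1]}r<\infty$. Then there are $\theta\ge0$ and $C\in(0,\infty)$ with
$$P(Y\ge0\text{ on }[0,T])\sim Ce^{-\theta T}.$$
Moreover, for each $H>0$ there is $C_H\in(0,\infty)$ with $P(t^HY_{\log t}\le1\text{ for }0<t\le T)\sim C_HT^{-\theta}$.

In particular, fractional Brownian motion satisfies $P(\max_{[0,T]}B^H\le1)\sim C_HT^{-(1-H)}$ for every $H\in(0,1)$.

### What was known

*Integrated walks.* Aurzada and Dereich [AD] proved universality up to powers of $\log T$, assuming exponential moments. Aurzada and Simon [AS] conjectured that finite variance suffices for universality of the exponent.

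More was known for $\alpha=1$. Sinai [Si] obtained the order $n^{-1/4}$ for the simple walk, and Dembo, Ding and Gao [DDG] obtained it under finite variance. Exact asymptotics were proved by Vysotsky [V] for special classes of walks, and by Denisov and Wachtel [DW] under a moment of order $2+\delta$. The latter authors expected finite variance to suffice. Theorem 1 confirms this, proves the conjecture of [AS], and gives exact asymptotics for every $\alpha$.

*Polynomials.* Dembo, Poonen, Shao and Zeitouni [DPSZ] proved the estimate $n^{-b+o(1)}$ when all moments are finite. Ghosal and Mukherjee [GM] extended it to finite variance. The value $b=3/4$ is due to Poplavskyi and Schehr [PS] and to FitzGerald, Tribe and Zaboronski [FTZ]. The latter also found the constant for the Gaussian power series, using its Pfaffian structure. For general coefficients, for instance $\pm1$, I know of no earlier estimate that is sharp even up to constant factors.

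*Gaussian processes.* The general theory gives $e^{-\theta T+o(T)}$; see [FFM]. For fractional Brownian motion the exponent is due to Molchan [Mo]. Mönch [Mö] recently proved exact asymptotics for $H<1/2$. For $H>1/2$ the best bounds [AGP] differed by a power of $\log T$.

We do not compute the constants, or any new value of $\theta(\alpha)$.

### Method and tools

Section 2 shows that, given survival on a long interval, survival to its left and survival to its right are nearly independent. The proof uses log-concavity in place of a Markov property.

Sections 3–6 replace the increments by Gaussian ones, one dyadic block at a time, with summable *relative* errors. Gaussian approximation and Cameron–Martin shifts were used for these problems in [DPSZ, AD]. To reach finite variance we match truncated variances, as [FKK] did for the central limit theorem.

We use the Cameron–Martin formula, Slepian's inequality, Gaussian isoperimetry and concentration, and the log-concavity of Gaussian measures. We also need two facts about a standard Gaussian measure $\gamma$ conditioned on a convex set. Call the conditioned measure $\pi$.

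* (Brascamp–Lieb [BL].) $\operatorname{Var}_\pi f\le\pi(|\nabla f|^2)$.
* (Hargé [H].) If $f$ is convex and $\bar x$ is the mean of $\pi$, then $\int f(x-\bar x)\,d\pi\le\int f\,d\gamma$.

Both apply to our events by finite-dimensional approximation.

## 2. Gaussian persistence

Let $X$ be a continuous centred Gaussian process, indexed by an interval that is a union of *cells* $\Delta_j=[j,j+1)$. A *barrier* is a function $b$ with values in $(-\infty,\infty]$. Write
$$p_U(b)=P(X+b\ge0\text{ on }U),\qquad \|v\|=\sum_j\sup_{\Delta_j}|v| .$$
We omit $U$ when it is the whole index set, and put $\pi_b=P(\,\cdot\mid X+b\ge0)$.

Call $(X,b)$ *admissible* if, for some $c_0>0$ and some even sequence $\rho$ with $\sum(1+|k|)\rho_k<\infty$,

* (A1) $0\le\operatorname{Cov}(X_s,X_t)\le\rho_{i-j}$ for $s\in\Delta_i$, $t\in\Delta_j$;
* (A2) $\int_{\Delta_j}\operatorname{Cov}(X_s,X_t)\,ds\ge c_0$ for $t\in\Delta_j$;
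* (A3) $p_{\Delta_j}(b)\ge c_0$ for all $j$.

In the next three results $(X,b)$ is admissible, and constants depend only on $c_0$ and $\rho$. Raising $b$ preserves admissibility, and so does restricting to a subset, which amounts to putting $b=\infty$ elsewhere. Slepian's inequality gives
$$p_{U\cup U'}(b)\ge p_U(b)\,p_{U'}(b).\tag{2.1}$$
In the proofs we may assume that $b=\infty$ off a bounded set, so that $p(b)>0$. The general case follows by monotone limits.

Put $g_j=c_0^{-1}\int_{\Delta_j}X$ and $\phi_j(t)=\operatorname{Cov}(g_j,X_t)$. Then $\phi_j\ge\mathbf 1_{\Delta_j}$, and $\phi_j\le\rho_{i-j}/c_0$ on $\Delta_i$. Also $\operatorname{Var}\sum a_jg_j\le C\sum a_j^2$.

If (A1) and (A2) hold and $\sup_jE\sup_{\Delta_j}|X|<\infty$, a Cameron–Martin shift by a multiple of $\phi_j$ gives (A3) for every barrier that is bounded below.

**Lemma 4.**

(i) $e^{-C\|v\|-C\|v\|^2}p(b)\le p(b+v)\le e^{C\|v\|}p(b)$.

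(ii) If $V$ is a Gaussian process independent of $X$, not necessarily centred, and $E\|V\|\le\eta$, then $E\,p(b+V)=e^{O(\eta+\eta^2)}p(b)$.

(iii) If $p(b)>0$ and $g$ is centred and jointly Gaussian with $X$, then $|\pi_b(g)|\le C\|\operatorname{Cov}(g,X_\cdot)\|$.

*Proof.* Let $\mu_j(b)=\pi_b(g_j)$. For finitely supported $a$ and $g=\sum a_jg_j$, the Cameron–Martin formula gives
$$p\Big(b+s\sum a_j\phi_j\Big)\Big/p(b)=\pi_b\big(e^{sg-s^2\operatorname{Var}(g)/2}\big).$$
The logarithm of the left side is concave in $s$, with derivative $\sum a_j\mu_j(b)$ at $0$. Concavity and Jensen's inequality give
$$\sum a_j\mu_j(b)-C\sum a_j^2\ \le\ \log\frac{p(b+\sum a_j\phi_j)}{p(b)}\ \le\ \sum a_j\mu_j(b).\tag{2.2}$$
Since $\phi_j\ge0$, we have $\mu_j(b)\ge0$. We claim that
$$\mu_j(b)\le C.\tag{2.3}$$

Let $\mu^*=\sup\{\mu_j(b'):j,\ b'\ge b\}$. It is finite, because $\mu_j(b')\le E|g_j|/p(b)$. Fix $j$, $b'\ge b$ and an integer $r$. Let $b''$ equal $\infty$ on the cells $\Delta_i$ with $|i-j|\le r$, and equal $b'$ elsewhere. By (2.1) and the bounds on $\phi_j$,
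$$p(b')\ge c_0^{2r+1}p(b''),\qquad b'+\phi_j\le b''+c_0^{-1}\sum_{|i-j|>r}\rho_{i-j}\phi_i .$$
Apply the lower bound in (2.2) to $b'$ and the upper bound to $b''$:
$$\mu_j(b')-C\le\log\frac{p(b'+\phi_j)}{p(b')}\le(2r+1)\log\frac1{c_0}+\frac{\mu^*}{c_0}\sum_{|k|>r}\rho_k .$$
Choose $r$ so that the last term is at most $\mu^*/2$. Taking the supremum over $j$ and $b'$ proves (2.3).

Part (i) follows from (2.2) and (2.3) with $a_j=\pm\sup_{\Delta_j}|v|$. For (ii), average (i), using Gaussian concentration of $\|V\|$ for the upper bound and Jensen's inequality for the lower bound. For (iii), note that $\pi_b(g)$ is the derivative at $0$ of $s\mapsto\log p(b+s\operatorname{Cov}(g,X_\cdot))$, and apply (i). ∎

**Lemma 5.** For every $\varepsilon>0$ there is an integer $r$ such that $p_{U\cup U'}(b)\le e^\varepsilon p_U(b)p_{U'}(b)$ whenever $U\subset(-\infty,j-r)$ and $U'\subset[j+r,\infty)$ for some integer $j$.

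*Proof.* Put $\bar\rho=\rho+\rho*\rho$ and $\varepsilon_r=\sum_{k>2r}k\bar\rho_k$, so that $\varepsilon_r\to0$. Let $\gamma_{il}$ be independent standard normal variables, independent of $X$. Put
$$V=\sum_{i,l}\sqrt{\bar\rho_{l-i}}\;\gamma_{il}\,(\phi_i-\phi_l),$$
where $i$ and $l$ run over the cells meeting $U$ and $U'$ respectively. For $s\in U\cap\Delta_i$ and $t\in U'\cap\Delta_l$,
$$\operatorname{Cov}(V_s,V_t)\le\varepsilon_r\sum_k\phi_k(s)\phi_k(t)-\bar\rho_{l-i}\le-\rho_{l-i},$$
provided $\varepsilon_r\le c_0^2$. So the covariances of $X+V$ between $U$ and $U'$ are nonpositive. Slepian's inequality gives
$$E\,p_{U\cup U'}(b+V)\le E\,p_U(b+V)\;E\,p_{U'}(b+V).$$

Write $V=\sum a_k\phi_k$. Then $E\sum a_k^2\le2\varepsilon_r$. By (2.3), $\sum a_k\mu_k$ is centred normal with variance at most $C\varepsilon_r$. By (2.2) and Jensen's inequality, deleting $V$ changes each of the three expectations by a factor $e^{O(\varepsilon_r)}$. ∎

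**Proposition 6 (gluing).** For every $\varepsilon>0$ there is $\ell_\varepsilon$ such that any intervals $I,I'$ with $|I\cap I'|\ge\ell_\varepsilon$ satisfy
$$e^{-\varepsilon}p_I(b)\,p_{I'}(b)\le p_{I\cup I'}(b)\,p_{I\cap I'}(b)\le e^{\varepsilon}p_I(b)\,p_{I'}(b).$$

*Proof.* Write $\approx$ for equality up to a factor $e^{O(\varepsilon)}$, and put $P_U(v)=p_U(b+v)$. Take $r$ from Lemma 5. By (A3) and Gaussian isoperimetry, there is $R$ such that $p_U(b+R)\ge e^{-\varepsilon}$ whenever $U$ consists of $2r$ cells. Put
$$\gamma_j=R\sum_{j-r\le i<j+r}g_i,\qquad\beta_j=\operatorname{Cov}(\gamma_j,X_\cdot),\qquad F_j=e^{\gamma_j-\operatorname{Var}(\gamma_j)/2}.$$
Then $\beta_j\ge R$ on $[j-r,j+r)$. If $v\ge\beta_j$, then by (2.1) we may delete or restore the constraints in this window at the cost of a factor $e^{O(\varepsilon)}$. Lemma 5 therefore gives
$$P_U(v)\approx P_{U\cap(-\infty,j)}(v)\,P_{U\cap[j,\infty)}(v)\qquad(v\ge\beta_j).\tag{2.4}$$

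Choose $m$ integers in $I\cap I'$ at mutual distances at least $m$. Let $U$ be one of the four intervals $I$, $I'$, $I\cap I'$, $I\cup I'$. Let $\pi$ be the law conditioned on $X+b\ge0$ on $U$. By Cameron–Martin and Lemma 4(i),
$$\pi(F_j)=\frac{P_U(\beta_j)}{P_U(0)}\ge1,\qquad \pi(F_iF_j)=e^{\operatorname{Cov}(\gamma_i,\gamma_j)}\frac{P_U(\beta_i+\beta_j)}{P_U(0)}\le C_\varepsilon .$$
The Brascamp–Lieb inequality gives
$$\operatorname{Var}_\pi\sum a_jF_j\le\pi\Big(\sum_{i,j}a_ia_jF_iF_j\operatorname{Cov}(\gamma_i,\gamma_j)\Big)\le C_\varepsilon\sum a_j^2 .$$
So the $m\times m$ covariance matrix of the $F_j$ has operator norm at most $C_\varepsilon$. Its squared entries therefore sum to at most $C_\varepsilon^2m$.

Sum this bound over the four choices of $U$. We find one pair $i<j$ with $|\operatorname{Cov}_\pi(F_i,F_j)|\le C'_\varepsilon m^{-1/2}$ for all four. Also $\operatorname{Cov}(\gamma_i,\gamma_j)\to0$ as $m\to\infty$. For $m$ large in terms of $\varepsilon$, we conclude that
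$$P_U(0)\,P_U(\beta_i+\beta_j)\approx P_U(\beta_i)\,P_U(\beta_j).\tag{2.5}$$

Split $U$ at $i$ and $j$ into $U_1$, $U_2=[i,j)$ and $U_3$. For large $m$, both $\|\beta_j\mathbf 1_{U_1}\|$ and $\|\beta_i\mathbf 1_{U_3}\|$ are at most $\varepsilon$. By (2.4) and Lemma 4(i),
$$P_U(\beta_i+\beta_j)\approx P_{U_1}(\beta_i)\,P_{U_2}(\beta_i+\beta_j)\,P_{U_3}(\beta_j),$$
$$P_U(\beta_i)\approx P_{U_1}(\beta_i)\,P_{U_2\cup U_3}(\beta_i),\qquad P_U(\beta_j)\approx P_{U_1\cup U_2}(\beta_j)\,P_{U_3}(\beta_j).$$
Substituting in (2.5),
$$P_U(0)\approx\frac{P_{U_1\cup U_2}(\beta_j)\;P_{U_2\cup U_3}(\beta_i)}{P_{U_2}(\beta_i+\beta_j)} .$$
The first factor in the numerator depends only on the left end of $U$, and the second only on the right end. The denominator does not depend on $U$. Hence $P_{I\cup I'}(0)P_{I\cap I'}(0)\approx P_I(0)P_{I'}(0)$. ∎

### Proof of Theorem 3

The pair $(Y,0)$ is admissible. Put $q(T)=P(Y\ge0\text{ on }[0,T])$. By (2.1), the limit $\theta=-\lim T^{-1}\log q(T)$ exists and is finite.

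Fix $\ell\ge\ell_\varepsilon$ and let $f(s)=\log(q(\ell+s)/q(\ell))$. Proposition 6 gives $|f(s+t)-f(s)-f(t)|\le\varepsilon$ for all $s,t\ge0$. Hence $|f(ns)/n-f(s)|\le\varepsilon$. Letting $n\to\infty$ gives
$$|f(s)+\theta s|\le\varepsilon\qquad\text{for all }s\ge0.$$
So $\log(e^{\theta T}q(T))$ is Cauchy as $T\to\infty$. This proves the first assertion.

Next, let $(X,b)$ be any admissible pair on $\mathbb R$ such that
$$\lim_{R\to\infty}\ \sup_{T>R}\Big|\log\frac{p_{[R,T]}(b)}{q(T-R)}\Big|=0.\tag{2.6}$$
Glue $(-\infty,2R]$ to $[R,T]$. As $R\to\infty$, uniformly in $T\ge2R$, we get
$$e^{\theta T}p_{(-\infty,T]}(b)=e^{o(1)}\,e^{2\theta R}p_{(-\infty,2R]}(b).$$
Consequently,
$$\lim_{T\to\infty}e^{\theta T}p_{(-\infty,T]}(b)\ \text{ exists in }[0,\infty),\text{ and is positive if }p_{(-\infty,0)}(b)>0.\tag{2.7}$$

Take $X=-Y$ and $b(u)=e^{-Hu}$. Lemma 4(i) gives (2.6). Also $p_{(-\infty,0)}(b)\ge\prod_{j<0}p_{\Delta_j}(b)>0$, since $1-p_{\Delta_j}(b)\le Ce^{Hj}$. This proves the second assertion.

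Finally, $e^{-Hu}B^H_{e^u}$ is stationary with nonnegative, exponentially decaying covariance, and its exponent is $1-H$ by [Mo]. ∎

## 3. Gaussian noise with varying variance

We treat two cases in parallel: (W) for Theorem 1 and (P) for Theorem 2. Let $k(y)=(1-y)_+^\alpha$ in (W) and $k(y)=e^{-y}$ in (P). For a function $\sigma$, called the *profile*, put
$$X^\sigma_u=e^{-u/2}\int_0^\infty k(se^{-u})\,\sigma(s)\,dW_s .$$
The process $X^1$ is stationary, with covariance of order $e^{-|u-v|/2}$. From now on $q(T)\sim Ce^{-\theta T}$ is its persistence probability.

In (W), $\theta=\theta(\alpha)\le1/2$, by the second part of Theorem 3. In (P), the correlation is $\operatorname{sech}((u-v)/2)$, and $\theta=3/16$ by [PS, FTZ].

If $1/2\le\sigma\le1$, the covariances of $X^\sigma$ are comparable to those of $X^1$, and its increments have no larger variance. So $X^\sigma$ with a barrier bounded below is admissible, uniformly in $\sigma$.

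**Lemma 7.** Let $\sigma$ be a nondecreasing step function with finitely many values, all in $[1/2,1]$. For every bounded interval $I$ and every $m>0$,
$$\Big|\log\frac{P(X^\sigma\ge0\text{ on }I)}{q(|I|)}\Big|\le C\min\Big\{1,\ 1-\sigma(m)+\big(me^{-\inf I}\big)^{1/2}\Big\}.$$

*Proof.* Let $f(c)=P(X^{\sigma\wedge c}\ge0\text{ on }I)$. We first show that $\log f$ is $C$-Lipschitz on $[1/2,1]$.

Fix $c$ and put $X=X^{\sigma\wedge c}$. For small $\delta$ of a given sign,
$$X^{\sigma\wedge(c+c\delta)}=X'+(1+\delta)X'',$$
where $X'$ and $X''$ are the parts of $X$ coming from the noise before and after some time $e^{u_0}$. If $u_0=\pm\infty$, then $f$ does not change. Otherwise let $V_u=X''_u$ for $u<u_0$ and $V_u=X'_u$ for $u\ge u_0$. We have
$$E\sup_u e^{|u-u_0|/2}|V_u|\le C.\tag{3.1}$$
For $u\ge u_0$ this follows from integration by parts and Doob's inequality. For $u<u_0$, $X''_u$ vanishes in (W). In (P) it is $\exp(-e^{u_0-u})$ times a process of the form $X^\tau$ with $0\le\tau\le1$.

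Let $g$ be $\sum_je^{-|j-u_0|/4}g_j$, normalised to variance one, and let $\phi=\operatorname{Cov}(g,X_\cdot)$. Then $\phi(u)\ge C^{-1}e^{-|u-u_0|/4}$ and $\|\phi\|\le C$. Put
$$\Xi=\sup|V|/\phi,\qquad\mathfrak m=\inf_IX/\phi .$$
Divide $X'+(1+\delta)X''$ by $1+\delta$ on $u\ge u_0$, which does not change its sign. The result differs from $X$ by at most $2|\delta|\,\Xi\,\phi$. Therefore
$$|f(c+c\delta)-f(c)|\le P(|\mathfrak m|\le2|\delta|\Xi).$$

Condition on the noise orthogonal to $g$. Then $\mathfrak m=g+\mathfrak m_0$ with $\mathfrak m_0$ fixed, and by (3.1) $\Xi$ is a $C$-Lipschitz function of $g$. The maximum of the normal density on $[a-1,a+1]$ is at most $C$ times its integral over $[a-2,a+2]$, uniformly in $a$. Hence
$$P(|\mathfrak m|\le2|\delta|\Xi)\le C|\delta|\,E[1+\Xi;\ \mathfrak m\ge-2]+P(2|\delta|\Xi>1).$$
The last term is $o(\delta)$. By Lemma 4(i), $P(\mathfrak m\ge-2)\le Cf(c)$.

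Let $\pi=P(\,\cdot\mid\mathfrak m\ge-2)$. We have
$$0\le\operatorname{Cov}(V_u,X_v)\le C\min\{e^{-|u-v|/2},e^{-|u-u_0|/2}\},$$
so Lemma 4(iii) gives $|\pi(V_u)|\le C\phi(u)$. Hargé's inequality and (3.1) now give $\pi(\Xi)\le E\Xi+C\le C'$. Thus $|f(c+c\delta)-f(c)|\le C|\delta|f(c)+o(\delta)$ at every $c$, which proves the Lipschitz bound.

Since $f(1/2)=q(|I|)$, the bound $C$ in the lemma follows. For the other bound, first replace $\sigma$ by $\sigma\wedge\sigma(m)$, at cost $C(1-\sigma(m))$. In law, $\sigma(m)X^1$ is $X^{\sigma\wedge\sigma(m)}$ plus an independent $X^\tau$ with $0\le\tau\le\mathbf 1_{[0,m]}$. Integration by parts gives $E\|X^\tau\mathbf 1_I\|\le C(me^{-\inf I})^{1/2}$. Apply Lemma 4(ii). ∎

In (P) we also need noise on a finite interval. Let $\sigma:[0,L]\to[1/2,1]$ be a step function, symmetric about $L/2$ and nondecreasing on $[0,L/2]$. For $\lambda\in\mathbb R$ put
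$$G(\lambda)=\int_0^Le^{-\lambda s}\sigma(s)\,dW_s,\qquad \tilde X_u=\frac{(|\lambda|+1/L)^{1/2}}{\max(1,e^{-\lambda L})}\,G(\lambda),\qquad u=\operatorname{sgn}(\lambda)\log(1+|\lambda|L).$$
The law of $\tilde X$ is invariant under $u\mapsto-u$. For $\lambda,\mu\ge0$,
$$\int_0^1e^{-(\lambda+\mu)s}ds\asymp\frac1{1+\lambda+\mu},\qquad\int_0^1e^{-\lambda s-\mu(1-s)}ds\le\frac C{(1+\lambda)(1+\mu)} .$$
After scaling, these show that the covariance of $\tilde X$ is at most $Ce^{-|u-v|/2}$, and at least $c$ within a cell. Differentiation gives $E|\partial_u\tilde X_u|^2\le C$. So $\tilde X$ with a barrier bounded below is admissible, uniformly in $L$ and $\sigma$.

**Lemma 8.** For $1/L\le\lambda_1<\lambda_2$ and $0<m\le L/2$,
$$\Big|\log\frac{P(G\ge0\text{ on }[\lambda_1,\lambda_2])}{q(\log(\lambda_2/\lambda_1))}\Big|\le C\min\Big\{1,\ 1-\sigma(m)+\sqrt{m\lambda_2}+e^{-\lambda_1L/2}\Big\}.$$
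Moreover $P(\tilde X\ge0\text{ on }I)\asymp e^{-\theta|I|}$, uniformly over bounded intervals $I$.

*Proof.* Use the variable $-\log\lambda$. Both $\sqrt\lambda\,G(\lambda)$ and $X^{\sigma(\cdot\wedge L/2)}$ equal $X^{\sigma\mathbf 1_{[0,L/2]}}$ plus an independent $X^\tau$ with $0\le\tau\le\mathbf 1_{[L/2,\infty)}$. The common part is uniformly admissible on the cells meeting $\{\lambda\ge1/L\}$. Also $E\|X^\tau\mathbf 1_{\lambda\ge\lambda_1}\|\le Ce^{-\lambda_1L/2}$. Lemma 4(ii) and Lemma 7 give the first claim.

For the second claim, delete a bounded window around $u=0$. Apply the first claim on each side, and combine the two sides by (2.1) and Lemma 5. ∎

## 4. Replacing one block of increments

Let $\xi$ have the law of $S_1$ in (W) and of $\xi_1$ in (P). By scaling, assume $E\xi^2=1$, and $a=\alpha$ in (1.1). In each case we define a random function $Z$, a kernel $K_s$, a set $\mathcal X$ of sign functions, a rate $\mathfrak p$, and a family of *blocks*.

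**Case (W).** Replace $S$ by $-S$ for the first assertion of Theorem 1. Put $[t]=t$ if $J=[0,\infty)$ and $[t]=\lfloor t\rfloor$ otherwise. For $t\in[0,T]$ let
$$Z(t)=x+A_{[t]},\qquad K_s(t)=(t-s)_+^\alpha,\qquad\mathcal X=\{1\},\qquad\mathfrak p=T^{-\theta}.$$
The blocks are the intervals $(\ell,2\ell]$, $\ell=1,2,4,\dots$. We write $f\succ0$ for $f\ge0$. For the second assertion of Theorem 1, where $x=0$ and $J=\mathbb N_0$, the notation also requires $f>0$ on $[2,T]$.

**Case (P).** It suffices to treat positivity on $\mathbb R$, and then to apply the result to $-\xi$ as well. We condition on $\xi_0>0$ throughout. For $t=\pm e^{-\lambda}\ne0$ let
$$Z(t)=\sum_{i=0}^n\xi_it^i,\qquad K_s(t)=e^{-\lambda s},\qquad\mathcal X=\{1,\operatorname{sgn}\},\qquad\mathfrak p=n^{-3/4}.$$
Let $M$ be the power of two with $4M\le n<8M$. The blocks are $[\ell,2\ell)$ and $(n-2\ell,n-\ell]$ for $\ell=1,2,4,\dots,M/2$, together with $[M,n-M]$. We write $f\succ0$ for $f>0$. Since $n$ is even, the reflection $i\mapsto n-i$ preserves parity.

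In both cases we must prove that $P(Z\succ0)\sim C\mathfrak p$. Note that $K_s(t)$ is nonnegative and monotone in $s$.

Let $B$ be a block of length $\ell$. For paths $\Lambda=(\Lambda^\chi)_{\chi\in\mathcal X}$ on $B$, put
$$K\Lambda=\sum_\chi\chi\int_BK_s\,d\Lambda^\chi_s,$$
defined by integration by parts. Let $W^\chi$ be Brownian motions of variance $1/|\mathcal X|$ per unit time. Let $\Pi^\chi$ be compensated compound Poisson processes with Lévy measure $|\mathcal X|^{-1}P(\xi\in\cdot\,,|\xi|>\ell^{1/4})$. All these processes are independent. Put
$$\sigma_B'^{\,2}=E[\xi^2;|\xi|\le\ell^{1/4}],\qquad\sigma_B^2=E[\xi^2;|\xi|\le\ell^{1/2}].$$
We consider three possible contributions of $B$:

* *original:* the contribution to $Z$ of the increments, or coefficients, in $B$;
* *mixed:* $K(\sigma_B'W+\Pi)$;
* *Gaussian:* $K(\sigma_BW)$.

A *hybrid* is obtained from $Z$ by giving each block one of these types, with independent contributions. Blocks shorter than a large fixed power of two $N_0$ stay original. Thus all Brownian coefficients lie in $[1/2,1]$. In (W), the types of blocks beyond $T$ are irrelevant.

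A *move* at $B$ changes it from original to mixed or, if neither neighbour is original, from mixed to Gaussian.

Let $B^*$ be the union of $B$ and its two neighbours. Define
$$w_B(t)=\sqrt\ell\;t^\alpha\,\mathbf 1_{t>\ell/2}\ \text{ in (W)},\qquad w_B(t)=\sqrt\ell\,\sup_{s\in B^*}K_s(t)\ \text{ in (P)}.$$
By integration by parts and Doob's inequality, every contribution $f$ of a block in $B^*$ satisfies
$$|f|\le\Xi\,w_B\quad\text{with}\quad E\Xi^2\le C.\tag{4.1}$$
The same holds for its Brownian and Poisson parts separately. For the Brownian parts, all moments of $\Xi$ are bounded.

Put $\psi(y)=\min(|y|^{9/4},|y|^{3/2})$ and
$$\varepsilon_B=C\ell^{-c}+C\ell\,E\psi(\xi/\sqrt\ell).$$
Summing over powers of two, $\sum_\ell\ell\,\psi(y/\sqrt\ell)\le Cy^2$. Since $E\xi^2<\infty$, it follows that
$$\sum_{|B|\ge N}\varepsilon_B\to0\quad\text{as }N\to\infty,\text{ uniformly in }T\text{ and }n.\tag{4.2}$$

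**Proposition 9.** The constants in $\varepsilon_B$ can be chosen so that the following holds. Let a move at $B$ turn the hybrid $H$ into $H'$. Let $v$ be a nonnegative linear combination of the functions $w_{B'}$. Then
$$|P(H+v\succ0)-P(H'+v\succ0)|\le\varepsilon_B\sum_{d=1,2,4,\dots}d^{-3/2}\,P(H'+v+d\,w_B\succ0).$$
This also holds conditionally on any contributions from outside $B^*$.

*Proof.* Condition on everything outside $B^*$, and let $z$ be its sum with $v$. Put
$$D(z)=\inf\{d\ge1:z+dw_B\succ0\}\in[1,\infty].$$
By (4.1), $P(H'+v+dw_B\succ0)\ge1/2$ once $d\ge D(z)+C$. So it suffices to bound the left side by $\varepsilon_BD(z)^{-3/2}$. We shall use that
$$D(z+f)^{-1}\le(1+\Xi)\,D(z)^{-1}\quad\text{if }|f|\le\Xi w_B.\tag{4.3}$$

### From original to mixed

By (4.1), both probabilities are at most $CD(z)^{-2}$. It is therefore enough to bound their difference by $C\ell^{-c}$, uniformly in $z$, and then take a weighted geometric mean of the two bounds.

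*Coupling.* Let $\Lambda^\chi$ be the original noise path on $B$. In (W) it is the increment of $S$. In (P) the two paths are the partial sums of the even and of the odd coefficients. Measure time $s$ from the start of $B$.

In $L^2$, $\Lambda^\chi_s$ is within $O(1)$ of a random walk with step law $\xi$, evaluated at $\lfloor s/|\mathcal X|\rfloor$. Evaluate this walk instead at an independent Poisson process of rate $1/|\mathcal X|$. The mean square change is $O(\sqrt\ell)$. The new process is $\Pi^\chi+\Pi'$, where $\Pi'$ is the compensated process of jumps of size at most $\ell^{1/4}$, and is independent of $\Pi^\chi$.

By Skorokhod embedding, $\Pi'_i=\beta(\tau_i)$ at integer times, for a standard Brownian motion $\beta$ independent of $\Pi^\chi$. The increments of $\tau$ are i.i.d., with mean $v'=\sigma_B'^{\,2}/|\mathcal X|$ and variance at most $CE(\Pi_1')^4\le C\ell^{1/2}$. Hence, for $i\le\ell$,
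$$E(\beta(\tau_i)-\beta(iv'))^2=E|\tau_i-iv'|\le C\ell^{3/4}.$$
So we can couple the paths so that $\mathcal E=\Lambda-\sigma_B'W-\Pi$ satisfies
$$\sup_sE|\mathcal E_s|^2\le C\ell^{3/4},\qquad E\sup_s|\mathcal E_s|^2\le C\ell.\tag{4.4}$$

Let $e_B=t^\alpha\mathbf 1_{t>\ell}$ in (W), and $e_B=(1+\ell|\lambda|)\sup_{s\in B}K_s$ in (P). Fix $p>\max(2,1/\alpha)$ in (W), and $p=3$ in (P). Integration by parts and Hölder's inequality give
$$|K\mathcal E|\le C\Big(|\mathcal E_\ell|+\Big(\frac1\ell\int_0^\ell|\mathcal E_s|^p\,ds\Big)^{1/p}\Big)e_B .$$
Interpolating between the two bounds in (4.4), the bracket has mean $O(\ell^{1/2-c})$.

In (P), the original contribution is exactly $K\Lambda$. In (W), it differs from $K\Lambda$ by at most $C\ell^{-c}\sup|\Lambda|\,e_B$, by (1.1) and $|t-[t]|\le1$. Now decrease $c$ and apply Markov's inequality. Outside an event of probability $C\ell^{-c}$,
$$|H-H'|\le y\,e_B,\qquad y=\ell^{1/2-c}\ge1.\tag{4.5}$$

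*Anticoncentration.* Let $\mathfrak m=\inf(H+v)/e_B$. The infimum is over $\{t>\ell\}$ in (W). In (P) we consider two infima, over $\{\lambda\ge0\}$ and over $\{\lambda\le0\}$. Under (4.5), the two survival events can differ only if $|\mathfrak m|\le y$ for one of these infima. It remains to prove that
$$P(|\mathfrak m|\le y)\le Cy/\sqrt\ell.\tag{4.6}$$

Let $I$ be the left half of the left neighbour of $B$. For $\{\lambda\le0\}$, use the right half of the right neighbour instead. Adding mass $h>0$ in $I$ to the noise with $\chi=1$ raises $H$ by at least $c\,h\,e_B$ on the region considered. So it raises $\mathfrak m$ by at least $ch$.

If this noise has a Brownian component, condition on everything except its total increment over $I$. The density of that increment is $O(\ell^{-1/2})$, and (4.6) follows.

Otherwise we use a Bernoulli decomposition, as in [AGKW].

* For i.i.d. variables, choose $h>0$ with $P(\xi\ge h)>0$. Condition on which variables lie in $(-\infty,0]\cup[h,\infty)$. For each of them, condition also on a presampled value in each of the two sets. Only the choice between the sets remains random.
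* For a Lévy process, choose $h$ so that jumps in $(h,\infty)$, or in $(-\infty,-h)$, have positive rate. In each unit interval, presample these jumps given that at least one occurs. Only their presence or absence remains random.

Condition on all other randomness too. Outside an event of probability $O(1/\ell)$, at least $c\ell$ i.i.d. bits remain, with a fixed nondegenerate law. Raising any one bit raises $\mathfrak m$ by at least $ch$. So the event that $\mathfrak m$ lies in a given interval shorter than $ch$ is an antichain. By the LYM inequality, its probability is at most the largest binomial probability, which is $O(\ell^{-1/2})$. This proves (4.6).

### From mixed to Gaussian

Rescale time by $\ell$ and the noise by $\sqrt\ell$, so that $|B|=1$. By (4.1) and (4.3), we may condition on the Poisson parts of the two neighbours and absorb them into $z$. Let $\Gamma$ be the sum of the Brownian parts of $H$ in $B^*$. Put
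$$Q(z)=P(z+\Gamma\succ0),\qquad\Psi_z(x)=\frac1{|\mathcal X|}\sum_\chi\int_BQ(z+x\chi K_s)\,ds .$$
Thus $\Psi_z(x)$ is the survival probability after adding a jump of size $x$ at a uniform position. By (4.1),
$$\Psi_z(x)\le C_p\big((1+|x|)/D(z)\big)^p\quad\text{for every }p>0.\tag{4.7}$$

**Claim.** There are numbers $a_1,a_2$, depending on $z$ and bounded by $C$, such that for all real $x$,
$$\big|\Psi_z(x)-\Psi_z(0)-a_1x-a_2x^2\mathbf 1_{|x|\le1}\big|\le C\,D(z)^{-3/2}\,\psi(x).\tag{4.8}$$

*Step 1: derivatives in positive directions.* For $f\in L^2(B^*)$ put $Kf=\int K_sf(s)\,ds$. Adding $\chi Kf$ to $\Gamma$ is a Cameron–Martin shift of norm $O(\|f\|_2)$. Let $Q'_f(z)$ be the derivative of $Q$ in the direction $Kf$. It is linear in $f$, bounded by $C\|f\|_2$, and nonnegative if $Kf\ge0$.

If $Kf\ge0$ and $\zeta$ is a Cameron–Martin shift of norm at most $\eta\le1/2$, then
$$Q'_f(z+\zeta)\le e^2Q'_f(z)+C\|f\|_2\,e^{-c/\eta^2}.\tag{4.9}$$
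To see this, normalise the shift given by $f$, and let $g$ be the standard normal coordinate along it. Given the orthogonal noise, survival means that $g$ exceeds a threshold $\tau\in[-\infty,\infty]$. With $\mathfrak n$ the normal density,
$$Q'_f(z)=E\,\mathfrak n(\tau),\qquad Q'_f(z+\zeta)=E\big[\mathfrak n(\tau-a)\,e^{g'-\operatorname{Var}(g')/2}\big].$$
Here $|a|\le\eta$, and $g'$ is centred normal with variance at most $\eta^2$. On $\{|\tau|\le1/\eta,\ g'\le1\}$, the second integrand is at most $e^2\mathfrak n(\tau)$. The complement contributes $O(e^{-c/\eta^2})$. This proves (4.9).

*Step 2: polynomial approximation.* Let $y$ be small and $r=y^{3/2}$. For $s\in B$ define
$$h_s=\tfrac1r\mathbf 1_{[s,s+r]},\quad f_s=\tfrac1r\mathbf 1_{[s-r,s]}-h_s\qquad\text{in (W)},$$
$$h_s=\tfrac1{2r}\mathbf 1_{[s-r,s+r]},\quad f_s=\tfrac1{4r}\mathbf 1_{[s-2r,s+2r]}-h_s\qquad\text{in (P)}.$$
These functions have $L^2$ norm $O(r^{-1/2})$, and
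$$|K_s-Kh_s|\le Kf_s .$$
In (W) this follows from monotonicity in $s$. In (P) it follows from convexity of $u\mapsto\sinh(u)/u$.

The function $\bar f=\int_Bf_s\,ds$ is bounded by $1$, and vanishes except within $2r$ of the endpoints of $B$. Since $K_s$ is monotone in $s$, this gives $K\bar f\le Cr\,K\mathbf 1_{B^*}$. Hence
$$\int_BQ'_{f_s}(z)\,ds=Q'_{\bar f}(z)\le Cr.\tag{4.10}$$

Let $|x|\le y$. Both $Q(z+x\chi K_s)$ and $Q(z+x\chi Kh_s)$ lie between the two numbers $Q(z+x\chi Kh_s\pm yKf_s)$. The shifts in these two numbers have norm $O(yr^{-1/2})=O(y^{1/4})$. By (4.9) and (4.10),
$$\int_B|Q(z+x\chi K_s)-Q(z+x\chi Kh_s)|\,ds\le Cyr+Ce^{-c/\sqrt y}\le Cy^{5/2}.$$

By Cameron–Martin, the tenth derivative of $x\mapsto Q(z+x\chi Kh_s)$ is $O(r^{-5})$. Its Taylor remainder on $[-y,y]$ is therefore $O(y^{10}r^{-5})=O(y^{5/2})$. So on $[-y,y]$, $\Psi_z$ is within $Cy^{5/2}$ of a polynomial of degree at most $9$.

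By (4.7), $\Psi_z$ is also within $CD(z)^{-15}$ of the zero polynomial. Hence, for all $y\le1$, the best approximation error is at most
$$C\min\big(y^{5/2},D(z)^{-15}\big)\le\mathcal A\,y^{9/4},\qquad\mathcal A=CD(z)^{-3/2}.$$

*Step 3: one expansion for all scales.* This is Campanato's argument. Let $P_j$ be the approximating polynomial for $y=2^{-j}$. The coefficients of $P_0$ are $O(\mathcal A)$. By equivalence of norms on polynomials of degree at most $9$, the coefficient of $x^i$ in $P_{j+1}-P_j$ is $O(\mathcal A\,2^{j(i-9/4)})$.

For $i\le2$, the coefficient of $x^i$ in $P_j$ therefore converges to some $a_i=O(\mathcal A)$, with error $O(\mathcal A\,2^{j(i-9/4)})$. For $i\ge3$, the coefficient itself has that order. Choosing $2^{-j-1}<|x|\le2^{-j}$ gives (4.8) for $|x|\le1$. For $|x|>1$, use (4.7) with $p=3/2$. This proves the Claim.

*Step 4: interpolation.* Let
$$\nu=\ell\,P(\xi/\sqrt\ell\in\cdot\,,|\xi|>\ell^{1/4}),\qquad m_1=\int x\,d\nu,\qquad m_2=\int_{|x|\le1}x^2\,d\nu=\sigma_B^2-\sigma_B'^{\,2}.$$
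For small $\eta>0$ put
$$\nu_\eta=\frac{m_2}{2\eta^2}(\delta_\eta+\delta_{-\eta})+\frac{|m_1|}\eta\,\delta_{\eta\operatorname{sgn}m_1}.$$
This measure has first moment $m_1$ and second moment $m_2+o(1)$. Also $\int\psi\,d\nu_\eta\to0$ as $\eta\to0$.

For $u\in[0,1]$, let $\Pi_u$ have independent compensated Poisson components with Lévy measure $|\mathcal X|^{-1}(u\nu+(1-u)\nu_\eta)$. The compensator does not depend on $u$. Put $z_u=z+K\Pi_u$. The differentiation formula for finite Poisson processes [LP, Ch. 19] gives
$$\frac d{du}E\,Q(z_u)=E\int\big(\Psi_{z_u}(x)-\Psi_{z_u}(0)\big)\,(\nu-\nu_\eta)(dx).$$
Insert (4.8). The linear terms cancel, and the quadratic terms are $o(1)$. By (4.3) and Doob's inequality, $ED(z_u)^{-3/2}\le CD(z)^{-3/2}$. Hence
$$|EQ(z_1)-EQ(z_0)|\le CD(z)^{-3/2}\int\psi\,d\nu+o(1).$$

Here $EQ(z_1)$ is the survival probability with $B$ mixed. As $\eta\to0$, $\Pi_0$ converges in law to $\sqrt{m_2}$ times an independent copy of $W$. The map $\Lambda\mapsto Q(z+K\Lambda)$ is Lipschitz in the supremum norm, because $|K\Lambda|\le C\sup|\Lambda|\,K\mathbf 1_{B^*}$. So $EQ(z_0)$ tends to the survival probability with $B$ Gaussian. Since $\int\psi\,d\nu\le\ell E\psi(\xi/\sqrt\ell)$, the proof is complete. ∎

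## 5. Hybrids that are Gaussian at large scales

Let $N\ge N_0$ be a power of two, and assume $T\ge4N$ or $n\ge64N$. Let $H_N$ be the hybrid whose blocks shorter than $N$ are original, whose blocks of length $N$ are mixed, and whose longer blocks are Gaussian. Write
$$H_N=z_N+Y_N+G_N .$$
Here $G_N$ is the sum of the Brownian parts of the mixed and Gaussian blocks. The term $Y_N$ consists of the blocks of length $N/2$ and the Poisson parts of the blocks of length $N$. The rest is $z_N$. The three terms are independent.

The process $G_N$ is of the type studied in Section 3.

* In (W), $G_N(N+e^u)=e^{u(\alpha+1/2)}X^\sigma_u$. Only finitely many steps of $\sigma$ matter up to time $T$.
* In (P), the two processes $G_N(\pm e^{-\lambda})$ are independent copies of $e^{-\lambda N}G(\lambda)$, with $L=n-2N$.

The profile has the required monotonicity, and $\sigma_B\to1$ as $|B|\to\infty$. For a function $v$, let $\hat v$ denote $v$ times the factor that turns $G_N$ into $X^\sigma$ or $\tilde X$, viewed as a function of $u$.

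Call the set $\{t>2N\}$ in (W), or $\{|\lambda|\le1/N\}$ in (P), the *core*. Put $w_*=\sum_{|B|=N}w_B$, a sum of one or two terms.

**Lemma 10.**

(a) If $z\ge w_*$ (the value $+\infty$ is allowed), $|B|\ge N$ and $d\ge1$, then
$$P(z+dw_B+G_N\ge0)\le Cd^{5/4}\,P(z+G_N\ge0),$$
with $C$ independent of $N$, $T$, $n$, $z$ and $B$.

(b) $c_N\mathfrak p\le P(w_*+G_N\ge0)\le P(w_*+G_N\ge0\text{ on the core})\le C_N\mathfrak p$.

(c) For fixed $N$, $\mathfrak p^{-1}P(H_N\succ0\mid z_N,Y_N)$ converges almost surely to a finite limit. In (P), the noise near each end of $[0,n]$ is kept fixed as $n$ varies.

*Proof.* We first show that
$$P(w_*+G_N\ge0\text{ off the core})\ge c.\tag{5.1}$$
With probability at least $c$, we have $\int_0^s\sigma\,dW\ge-(N+s)/(2\sqrt N)$ for all $s$. Integrate by parts on this event. In (W) we get $G_N(t)\ge-\sqrt N\,t^\alpha$ for $t\le2N$. In (P) we get $G(\lambda)\ge-\sqrt N$ for $\lambda\ge1/N$, and the other three ends are handled by symmetry and (2.1). This proves (5.1).

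(a) Let $\ell=|B|$. We choose a subset $U$ of the core such that $d\hat w_B$, restricted to the rest of the core, has norm $\|\cdot\|$ at most $C$.

In (W), $\hat w_B\le C\sqrt{\ell/t}\,\mathbf 1_{t>\ell/2}$ on the core. Take for $U$ the part of the core in $(\ell/2,2d^2\ell]$. In the variable $u$ it has length at most $2\log d+C$. Lemma 7 gives $P(G_N\ge0\text{ on }U)\ge cd^{-2\theta}\ge cd^{-1}$.

In (P), by reflection we may assume that $B$ is a left block or the middle block. On the core,
$$\hat w_B\le C\sqrt{\ell(|\lambda|+1/L)}\,\big(e^{-c\lambda\ell}\mathbf 1_{\lambda\ge0}+e^{-c|\lambda|L}\mathbf 1_{\lambda<0}\big).$$
For each sign of $t$, take the part of the core in
$$\big\{\lambda\ge0:\ (d^2\ell)^{-1}-L^{-1}\le\lambda\le\sqrt d/\ell\big\}\ \cup\ \big[-\sqrt d/L,\,0\big].$$
These two intervals have total length at most $3\log d+C$ in the variable $u$. Lemma 8 and (2.1) give $P(G_N\ge0\text{ on }U)\ge cd^{-6\theta}=cd^{-9/8}$.

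In both cases, on the core outside $U$, the function $d\hat w_B$ is bounded and decays at least geometrically from cell to cell. So its norm there is bounded, as required.

Now drop the constraints on $U$ and off the core. Remove $dw_B$ by Lemma 4(i). Then restore the constraints by (2.1), (5.1) and the bounds just obtained. This proves (a).

(b) The restriction of $\hat w_*$ to the core has bounded norm. In the variable $u$, the core has length $\log(T/N)+O(1)$ in (W), and $2\log(n/N)+O(1)$ for each sign in (P). Apply Lemma 4(i), Lemmas 7 and 8, (2.1) and (5.1).

(c) Let $b$ be the normalised form of $z_N+Y_N$. On a compact $u$-interval, $\inf(X+b)/\phi$ has no finite atom when $\phi$ is a positive Cameron–Martin function. So strict and weak inequalities agree almost surely where $G_N$ is nondegenerate.

In (W), the constraint on $[0,N]$ is decided by $z_N+Y_N$ and does not depend on $T$. For $u\ge0$ we have $b(u)=O(e^{-u/2})$. If $p_{(-\infty,0)}(b)=0$, there is nothing to prove. Otherwise $(X^\sigma,b)$ is admissible. Lemma 4(i) and Lemma 7 with $m=e^{R/2}$ give (2.6), and (2.7) finishes this case.

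In (P), fix a sign of $t$. We must show that $L^{2\theta}p(b)$ converges. We have
$$z_N+Y_N=v_1(\lambda)+e^{-\lambda n}v_2(-\lambda),$$
where $v_1,v_2$ are Laplace transforms of fixed signed measures on $[0,2N]$. Almost surely, each measure consists of finitely many atoms, none at $N$, and a bounded density on $[N,2N]$.

So, as $\lambda\to\infty$, $\sqrt\lambda\,e^{\lambda N}v_i(\lambda)$ either tends to $-\infty$ or is bounded below. If it tends to $-\infty$ for some $i$, then $p(b)=0$ for all $n$. Otherwise $b$ is bounded below uniformly in $n$, so $(\tilde X,b)$ is admissible uniformly in $n$. Moreover $b=O(\sqrt{|\lambda|+1/L})$ for $|\lambda|\le1$.

Cover the $\lambda$-axis by the five intervals
$$\pm[R^{-2},\infty),\qquad\pm[R/L,\,1/R],\qquad[-R^2/L,\,R^2/L].$$
For large $n$, their four overlaps have length $\log R+O(1)$ in the variable $u$. Let $o(1)$ refer to $n\to\infty$ followed by $R\to\infty$. By Proposition 6, $p(b)$ equals $e^{o(1)}$ times the product of the five survival probabilities, divided by the product for the four overlaps. We examine these factors.

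* On $\pm[R/L,1/R]$ and on the overlaps, use Lemma 4(i) and Lemma 8 with $m=\sqrt R$. The probabilities are $e^{o(1)}q(\log(L/R^2))$ and $e^{o(1)}q(\log R)$ respectively.
* On the central interval, $b\to0$ as $n\to\infty$, and $\sigma(Ls)\to1$ for $0<s<1$. Adding independent noise with profile $\sqrt{1-\sigma^2}$ gives the process with profile $1$. By Lemma 4(ii), the probability tends to $P(\int_0^1e^{-ys}dW_s\ge0\text{ for }|y|\le R^2)$.
* On $[R^{-2},\infty)$, increasing $n$ changes only the noise beyond $M-N$ and the term $e^{-\lambda n}v_2(-\lambda)$. After normalisation, their expected norms on this interval tend to $0$. By Lemma 4(ii), the probabilities form a Cauchy sequence. The other end is symmetric.

For each $R$, therefore, $L^{2\theta}p(b)$ is $e^{o(1)}$ times a sequence that converges as $n\to\infty$. Letting $R\to\infty$ proves (c). ∎

## 6. Proofs of Theorems 1 and 2

### Adding up the errors

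We can pass from $Z$ to $H_N$ with at most two moves per block. First make all blocks of length at least $N$ mixed. Then make the blocks longer than $N$ Gaussian.

Consider any chain of moves $Z=H^0,H^1,\dots,H^m=H_N$, where the $i$th move is at $B_i$. Put $F_i(v)=P(H^i+v\succ0)$, possibly conditioned on $z_N$. Fix $z\ge w_*$ and put $\Phi(v)=P(z+v+G_N\ge0)$. Here $v$ ranges over nonnegative combinations of the $w_B$.

Suppose that $F_i\le\mathcal A_i\Phi$. Proposition 9 and Lemma 10(a) give
$$|F_{i-1}-F_i|\le C\varepsilon_{B_i}\mathcal A_i\,\Phi\sum_{d=1,2,4,\dots}d^{-1/4}\le C'\varepsilon_{B_i}\mathcal A_i\,\Phi .$$
The product $\prod_i(1+C'\varepsilon_{B_i})$ is bounded. Backward induction therefore shows that
$$F_m\le\mathcal A\,\Phi\quad\Longrightarrow\quad|F_{i-1}(0)-F_i(0)|\le C\mathcal A\,\varepsilon_{B_i}\,\Phi(0)\ \text{ for all }i.\tag{6.1}$$

### The limit exists

Let $z$ equal $w_*$ on the core and $+\infty$ elsewhere. On the core,
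$$z_N+Y_N\le\sum_{|B|=N}\Xi_Bw_B,$$
where the $\Xi_B\ge1$ are independent and $E\Xi_B^2\le C_N$. By Lemma 10(a),
$$P(H_N+v\succ0\mid z_N,Y_N)\le C\,\Phi(v)\prod_{|B|=N}\Xi_B^{5/4}.\tag{6.2}$$
By Lemma 10(b), $\Phi(0)\le C_N\mathfrak p$. So Lemma 10(c) and dominated convergence show that $\mathfrak p^{-1}P(H_N\succ0)$ has a finite limit for each $N$.

Now take a chain from $Z$ to $H_{N_0}$ that passes through $H_N$. Apply (6.1) and (6.2) at the fixed scale $N_0$, and sum over the moves made before $H_N$. We get
$$|P(Z\succ0)-P(H_N\succ0)|\le C\,\mathfrak p\sum_{|B|\ge N}\varepsilon_B,$$
with $C$ independent of $N$. By (4.2), $\mathfrak p^{-1}P(Z\succ0)$ converges to a finite limit.

### The limit is positive

By (4.1), $|Y_N|\le\sum_{|B|=N}\Xi_Bw_B$ everywhere, where now the independent variables $\Xi_B$ satisfy $E\Xi_B^2\le C$ uniformly in $N$. Choose $R$, independent of $N$, such that $P(\max_B\Xi_B\le R)\ge1/2$. Condition on a value of $z_N$ with
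$$z_N\succ0,\qquad z_N\ge(R+2)\,w_*,\tag{6.3}$$
and take $z=z_N-(R+1)w_*$.

Then $F_m(0)\ge\Phi(0)/2$. By Lemma 10(a), $F_m\le C\Phi$ with $C$ independent of $N$. Fix $N$ large. By (6.1), (4.2) and Lemma 10(b),
$$P(Z\succ0\mid z_N)\ge\Big(\frac12-C\sum_{|B|\ge N}\varepsilon_B\Big)\Phi(0)\ge\frac{c_N}4\,\mathfrak p .$$
It remains to show that, for each large $N$, the probability of (6.3) stays bounded away from $0$ as $T$ or $n$ tends to infinity.

**Case (W).** Here $z_N(t)=x+\int_0^{[t]}\kappa([t]-s)S_{s\wedge N/2}\,ds$. Choose $\eta\in[0,1]$ with $\eta\int_0^{N/2}\kappa\le x$, taking $\eta>0$ if $x>0$. Since $\int_0^t\kappa\sim t^\alpha$, there is $R'$, independent of large $N$, such that (6.3) holds on
$$\{S\ge-\eta\text{ on }[0,N/2]\}\cap\{S\ge R'\sqrt N\text{ on }[N/4,N/2]\}.$$
For a random walk we also include $S_1>0$ in the first event. This covers the strict version.

The first event has positive probability. For a random walk this is clear. For a Lévy process, optional stopping shows that the passage time below $-\eta$ cannot be bounded. The second event has positive probability for large $N$, by Donsker's theorem. Both events are increasing in the increments. By Harris's inequality (see [AD]), their intersection has positive probability, and it does not depend on $T$.

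**Case (P).** Choose $a'<0<a$ in the support of $\xi$, and a power of two $m$ with $(m-2)a\ge|a'|$. The polynomial
$$a(1+t+\dots+t^{m-2})+a't^{m-1}$$
is at least $a/2$ on $[-1,1]$. Polynomials with sufficiently close coefficients are at least $a/4$ there.

Require the first $N/2$ coefficients to follow this pattern periodically, within that tolerance. Require the same of the last $N/2$ coefficients, read backwards. This event has a positive probability that does not depend on $n$. On it,
$$z_N(t)=f_1(t)+t^nf_2(1/t),\qquad f_i(t)\ge\frac{aN}{8m}\,|t|^{N/2}\ \text{ on }[-1,1],$$
where $f_1,f_2$ have degree less than $N/2$ and bounded coefficients.

Let $0<|t|\le1$. There is $\eta_N>0$ such that $t^nf_2(1/t)\ge0$ for $|t|\ge1-\eta_N$. For smaller $|t|$, this term has modulus at most $CN|t|^{n-N/2}$, which is at most $f_1(t)/2$ once $n$ is large. The range $|t|\ge1$ is symmetric. Therefore
$$z_N(t)\ge\frac{aN}{16m}\max\big(|t|^{N/2},|t|^{n-N/2}\big)\ge\frac{a\sqrt N}{32m}\,w_*(t).$$
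This gives (6.3) for large $N$, and completes the proofs of Theorems 1 and 2. ∎
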